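\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\kk}{\mathbf k}
\newcommand{\LL}{\mathcal L}
\newcommand{\KK}{\mathcal K}
\newcommand{\PP}{\mathcal P}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\Prob}{Prob}

\begin{document}

\title[An asymptotic Fekete--Szeg\H{o} theorem]
{An asymptotic form of the Fekete--Szeg\H{o} theorem for finite unions of Jordan domains}
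\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a finite union of disjoint analytic Jordan domains, symmetric about the real axis and of capacity greater than one. We determine, up to a factor $1+o(1)$ as $n\to\infty$, the number of algebraic integers of degree $n$ with all conjugates in $E$. We also find how the conjugates are divided among the components of $E$. See Theorem~\ref{main} and Corollary~\ref{cor}.

The main step is a strong Szeg\H{o} type theorem for the volume of the set of real polynomials with all roots in a Jordan domain. This volume is the Pfaffian partition function of a $\beta=1$ ensemble. Following the approach of Widom and of Deift and Gioev, we evaluate it in a basis suited to $\beta=2$ rather than in a skew orthogonal basis. The dependence on the domain is then confined to one corner of the matrix and has a limit. A Riccati equation shows that the limit is nonzero and gives its value.
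\end{abstract}
\maketitle

\section{Introduction}\label{s1}

This paper is about real monic polynomials
\[
 P(z)=z^n+a_1z^{n-1}+\cdots+a_n=\prod_{j=1}^n(z-z_j)
\]
whose roots all lie in a given compact set $E\subset\C$, symmetric about $\R$. They form a region $\Omega_n(E)\subset\R^n$. With $dP=da_1\cdots da_n$, set
\[
 V_n(E)\equiv\int_{\Omega_n(E)}dP,\qquad N_n(E)\equiv\#\big(\Omega_n(E)\cap\Z^n\big).
\]
Let $R$ be the logarithmic capacity of $E$. Fekete \cite{Fe} proved that if $R<1$, then only finitely many algebraic integers have all their conjugates in $E$. Fekete and Szeg\H{o} \cite{FS} proved that if $R\ge1$, then every neighborhood of $E$ contains infinitely many complete sets of conjugates. The problem we consider is to find how many there are of each large degree, when $E$ is fixed and $R>1$.

The possible limiting distributions of the conjugates were found by Smith \cite{Sm} for $E\subset\R$, and by Orloski and Sardari in general (see \cite{OS}). The strongest count that we have found for general sets is also in \cite{OS}. It gives the \emph{logarithm} of the number of algebraic integers of degree $n$ with a prescribed distribution, with error $O(n^{2-\delta})$. For the interval $[-2\sqrt q,2\sqrt q]$, the bounds of DiPippo--Howe \cite{DH} and Lipnowski--Tsimerman \cite{LT} differ by a factor $e^{O(n\log n)}$. When $n$ is fixed and $E$ is dilated, the count is asymptotic to the volume, see \cite{DH,CH}.

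For a fixed general set $E$ there are three difficulties.

(a) The volume itself is unknown. For the closed unit disc $\D$ one has \cite{Fa}
\begin{equation}\label{dn}
 d_n\equiv V_n(\D)=\prod_{j=0}^{n-1}\int_{-1}^1(1-x^2)^{\lfloor j/2\rfloor}\,dx,
\end{equation}
but no such formula is available for a general domain.

(b) If $E$ is disconnected, the numbers of roots in the components fluctuate, and this causes oscillations in $n$.

(c) The region $\Omega_n(E)$ has very thin parts, and most of it has bounded width in some directions. So the count need not be asymptotic to the volume.

We now fix notation. An \emph{analytic domain} is a closed Jordan domain bounded by a regular real analytic curve. Throughout, $E=E_1\cup\cdots\cup E_\ell$ is a symmetric union of disjoint analytic domains, and $E_{\bar i}$ is the reflection of $E_i$. If $E\cap\R=\emptyset$ we take $n$ even. For a signed measure $X$ write
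\[
 X(a)\equiv\int a\,dX,\qquad I(X)\equiv-\iint\log|z-w|\,dX(z)\,dX(w).
\]
Let $\mu$ be the equilibrium measure of $E$. It has a positive analytic density with respect to arc length $ds$ on $\partial E$. Set
\[
 \omega_i\equiv\mu(E_i),\qquad a_*\equiv-\frac12\log\Big(2\pi\frac{d\mu}{ds}\Big).
\]
If $P$ has $n_i$ roots in $E_i$, put $\kk(P)\equiv(n_i-n\omega_i)_{i=1}^\ell$. This vector lies in
\[
 \KK_n\equiv\Big\{(n_i-n\omega_i)_i:\ n_i\in\Z,\ n_{\bar i}=n_i,\ \sum n_i=n\Big\},
\]
which is a translate of a fixed lattice within the span of that lattice. For $\kk\in\KK_n$, let $X_\kk$ minimize $I$ among measures on $\partial E$ with $X(\partial E_i)=k_i$ for all $i$, and set
\[
 p(\kk)\equiv\exp\big(X_\kk(a_*)-\tfrac12I(X_\kk)\big).
\]
Since $X_\kk$ is linear in $\kk$, this is a Gaussian weight. Define a symmetric bilinear form on smooth real functions on $\partial E$ by
\begin{equation}\label{sigma}
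 \sigma(a,a)\equiv\max_Y\big(2Y(a)-I(Y)\big)=\min_c\frac1{2\pi}\int_\C|\nabla(a-c)|^2\,dA.
\end{equation}
Here $Y$ runs over smooth densities on $\partial E$ with mass zero on each $\partial E_i$, $c$ runs over locally constant functions, and $a-c$ is extended as a bounded harmonic function off $\partial E$.

The arithmetic enters through the necklace polynomials
\[
 M_k(z)\equiv\frac1k\sum_{d|k}\text{M\"ob}(k/d)\,z^d,\qquad k\ge1,
\]
where M\"ob is the M\"obius function. Let $\LL$ be the set of their finite integer combinations, and put
\begin{equation}\label{theta}
\begin{aligned}
 \gamma_n(f,\kk)&\equiv\exp\Big(2\pi i\big[n\mu(f)+X_\kk(f)+\sigma(a_*,\re f)\big]-2\pi^2\sigma(\re f,\re f)\Big),\\
 \Theta_n(\kk)&\equiv\sum_{f\in\LL}\gamma_n(f,\kk).
\end{aligned}
\end{equation}

\begin{theorem}\label{main}
There is a constant $C(E)>0$ such that, with
\[
 A_n\equiv C(E)\,R^{n^2/2}\,e^{n\mu(a_*)}\Big(\frac{2\pi e}{n}\Big)^{n/2}n^{-\ell/4},
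\]
the following holds as $n\to\infty$.

(i) For any $R>0$,
\[
 V_n(E)=(1+o(1))\,A_n\sum_{\kk\in\KK_n}p(\kk).
\]

(ii) If $R>1$, the series $\Theta_n(\kk)$ converges absolutely and lies between two positive constants depending only on $E$. Moreover
\[
 N_n(E)=(1+o(1))\,A_n\sum_{\kk\in\KK_n}p(\kk)\,\Theta_n(\kk).
\]
\end{theorem}

Both sums over $\kk$ are bounded above and below by positive constants. Thus $A_n$ is the exact order of magnitude.

\begin{corollary}\label{cor}
Let $R>1$. The number of algebraic integers of degree $n$ with all conjugates in $E$ is $(1+o(1))\,nN_n(E)$. If $P$ is the minimal polynomial of a uniformly chosen one, then the law of $\kk(P)$ is within $o(1)$, in total variation, of the law proportional to $p(\kk)\Theta_n(\kk)$. In particular the number of conjugates in $E_i$ is $n\omega_i+O(1)$ in probability.
\end{corollary}

For connected sets we find the constant in closed form. Let $\Sigma$ be a symmetric analytic domain of capacity $R$. Let $\psi(u)=Ru+O(1)$ map $\{|u|>1\}$ conformally onto $\C\setminus\Sigma$, and let $\varphi:\D\to\Sigma$ be conformal, real and increasing on $[-1,1]$. Let $B$ be the Grunsky matrix of $\psi$, defined after \eqref{faber} below.

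\begin{theorem}\label{szego}
We have
\begin{equation}\label{tau}
 \lim_{n\to\infty}\frac{V_n(\Sigma)}{R^{n(n+1)/2}\,d_n}
 =\det(1-B^2)^{1/2}\bigg(\frac{\varphi'(1)\,\varphi'(-1)}{\psi'(1)\,\psi'(-1)}\bigg)^{1/16}.
\end{equation}
\end{theorem}

\begin{remark}
For polynomials with complex coefficients the roots form a determinantal ($\beta=2$) ensemble, and the corresponding limit is $\det(1-BB^*)$, see Johansson and Viklund \cite{JV}. Sinclair and Yattselev \cite{SY} had earlier used Faber polynomials for such ensembles. The last factor in \eqref{tau} has no counterpart for $\beta=2$.
\end{remark}

\begin{remark}
For $\ell>1$ the proof expresses $C(E)$ through constants of these two kinds and a Gaussian integral, and we have not simplified the result. We obtain no rate of convergence, and we do not treat components with corners, with holes, or with empty interior.
\end{remark}

We end the introduction with the formula on which the proof rests. For a symmetric analytic domain $\Sigma$ define the skew form
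\begin{equation}\label{skew}
\begin{aligned}
 \langle p,q\rangle\equiv{}&\iint_{(\Sigma\cap\R)^2}p(x)q(y)\sgn(y-x)\,dx\,dy\\
 &-2i\int_{\Sigma\cap\{\im z>0\}}\big(p(\bar z)q(z)-p(z)q(\bar z)\big)\,dA.
\end{aligned}
\end{equation}
By Sinclair's formula \cite{Si}, for \emph{any} real monic polynomials $q_j$ of degree $j-1$,
\begin{equation}\label{pf}
 V_n(\Sigma)=\Pf\big(\langle q_j,q_k\rangle\big)_{j,k=1}^n,\qquad n\text{ even}.
\end{equation}
For odd $n$ the matrix is bordered by a last column with entries $\int_{\Sigma\cap\R}q_j\,dx$, and by the corresponding row.

Deift and Gioev \cite{DG}, building on Widom \cite{W}, used the same freedom of basis for orthogonal and symplectic ensembles on the line. They take the polynomials of the $\beta=2$ problem. All that is not explicit then lies in one corner of a large matrix and converges as the size grows, and the essential task is to prove that a limiting determinant is nonzero. We follow this plan. Our $q_j$ are derivatives of Faber polynomials, which are asymptotically orthogonal for $\beta=2$. In this basis the matrix in \eqref{pf} is that of the disc, plus a correction that decays exponentially away from the upper left corner. The matrix of the disc is of Cauchy type, a structure that goes back to Chern and Vaaler \cite{CV}.

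Several other ideas are borrowed. The changes of variables in Subsections~\ref{osc} and \ref{clt} follow Johansson \cite{J1,J2}. The reduction to independent model ensembles in Section~\ref{s3} is patterned on Shcherbina \cite{Sh}. Discrete Gaussian filling numbers are familiar from multi-cut ensembles on the line, see \cite{BG}.

Section~\ref{s2} states the auxiliary results. Section~\ref{s3} deduces Theorem~\ref{main} and Corollary~\ref{cor} from them. Section~\ref{s4} compares lattice points with volume. Section~\ref{s5} proves that the limit in \eqref{tau} exists, and treats the fluctuations of the roots. Section~\ref{s6} evaluates the limit.

\textbf{Notational remark:} The letters $c,C$ denote positive constants independent of $n$, which may change from line to line. We write $\nu\equiv\sum_j\delta_{z_j}$ for the counting measure of the roots, and $g[z,w]\equiv(g(z)-g(w))/(z-w)$.

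\section{Auxiliary results}\label{s2}

We use two ensembles. For $\beta=1$ the polynomials are real and the sets are symmetric. For $\beta=2$ the polynomials are monic with complex coefficients. In terms of the roots, Lebesgue measure on the coefficients is
\begin{equation}\label{dens}
 \prod_{j<k}|z_j-z_k|\prod_{z_j\in\R}dz_j\prod_{\im z_j>0}2\,dA(z_j),\qquad\text{resp.}\qquad
 \prod_{j<k}|z_j-z_k|^2\prod_jdA(z_j).
\end{equation}
Let $g$ be an injective holomorphic map, commuting with conjugation if $\beta=1$. Applying $g$ to all the roots is then a map with Jacobian
\begin{equation}\label{jac}
 \prod_{j\le k}|g[z_j,z_k]|^\beta .
\end{equation}
For an analytic domain $\Sigma$, let $Z_{n,\beta}(\Sigma)$ be the volume of the polynomials with all roots in $\Sigma$. Thus $Z_{n,1}=V_n$, and a dilation by $R$ multiplies $Z_{n,\beta}$ by $R^{\beta n(n+1)/2}$. By \eqref{dn} and Wallis' formula, $d_n/d_{n-1}=\sqrt{2\pi/n}\,\big(1+\frac{(-1)^n}{4n}+O(n^{-2})\big)$. Together with the Gram formula in Subsection~\ref{pfaff} this gives
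\begin{equation}\label{disc}
 Z_{n,1}(\D)=(c+o(1))\frac{(2\pi)^{n/2}}{\sqrt{n!}},\qquad Z_{n,2}(\D)=\frac{\pi^n}{n!}.
\end{equation}

Suppose $\Sigma$ has capacity one, with exterior map $\psi(u)=u+O(1)$ and equilibrium measure $\mu_\Sigma$. We recall some standard facts, see \cite{P}. The Faber polynomials are defined by $F_0=1$ and
\begin{equation}\label{gen}
 \log\frac{\psi(u)-z}{u}=-\sum_{j\ge1}\frac{F_j(z)}{j}\,u^{-j}.
\end{equation}
They are monic, and for some $r<1$
\begin{equation}\label{faber}
 G_j(u)\equiv F_j(\psi(u))=u^j+\sum_{l\ge1}b_{jl}u^{-l},\qquad|b_{jl}|\le Cr^{j+l}.
\end{equation}
The Grunsky matrix $B_{jl}\equiv\sqrt{l/j}\,b_{jl}$ is symmetric and $\|B\|<1$. For $j\ge1$ we have $\mu_\Sigma(F_j)=0$, and $|F_j|\le C$, $|F_j'|\le Cj$ on $\Sigma$. For $\varrho>1$ let $\Sigma(\varrho)$ be the closed domain bounded by $\psi(\{|u|=\varrho\})$. A function $f$ holomorphic on $\Sigma(\varrho)$ equals $\sum f_jF_j$. Here $f_j$ is the coefficient of $u^j$ in $f\circ\psi$, so $|f_j|\le\varrho^{-j}\sup|f|$.

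\begin{theorem}\label{limit}
Let $\beta=1$ or $2$. There is a number $\tau_\beta(\Sigma)$ such that
\[
 \frac{Z_{n,\beta}(g_n\Sigma)}{(\capa g_n\Sigma)^{\beta n(n+1)/2}\,Z_{n,\beta}(\D)}\to\tau_\beta(\Sigma)
\]
whenever the $g_n$ are holomorphic, real if $\beta=1$, and tend to the identity uniformly on a neighborhood of $\Sigma$. Also $\tau_2(\Sigma)=\det(1-BB^*)>0$.
\end{theorem}

\begin{theorem}\label{nonzero}
The number $\tau_1(\Sigma)$ equals the right side of \eqref{tau}. In particular it is positive.
\end{theorem}

Theorem~\ref{szego} follows from these two statements. Next we describe the fluctuations. Let $\capa\Sigma=1$, choose $P$ uniformly among the polynomials with all roots in $\Sigma$, and set
\[
 Y\equiv\nu-n\mu_\Sigma,\qquad\|Y\|\equiv\sup_{j\ge1}\varrho^{-j}|Y(F_j)|.
\]
Let $D$ be the form \eqref{sigma} for the set $\Sigma$, with $D(a)\equiv D(a,a)$. Put $b\equiv\log|\psi'\circ\psi^{-1}|$ on $\partial\Sigma$, so that $\mu_\Sigma(b)=0$. Since $D(\re F_j)$ and $D(\im F_j)$ are $O(j)$, every smooth density $Y$ of mass zero on $\partial\Sigma$ satisfies
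\begin{equation}\label{normI}
 \|Y\|^2\le C\,I(Y).
\end{equation}

\begin{theorem}\label{fluct}
Let $\beta=1$ or $2$ and $\varrho>1$. Let $f$ be a polynomial, real if $\beta=1$.

(i) $\Prob(\|Y\|>s)\le Ce^{-cs^2}$ for all $s>0$.

(ii) If $D(\re f)=1$ and $\eps>0$, then $\Prob(Y(\re f)>s)\le Ce^{-(1-\eps)\beta s^2/2}$ for $0<s\le n^{2/3}$.

(iii) $Y(\re f)$ converges in law to a Gaussian with mean $\frac12D(\re f,b)$ and variance $D(\re f)/\beta$.
\end{theorem}

The passage from volumes to lattice points is given by the next theorem. We write $\|\cdot\|_E$ for the supremum norm on $E$.

\begin{theorem}\label{poisson}
Suppose $R>1$ and $V_n(E)\ge R^{n^2/2}n^{-Cn}$. Given sets $S_n\subset\KK_n$, put $\Omega\equiv\{P\in\Omega_n(E):\kk(P)\in S_n\}$. Then
\[
 \lim_{T\to\infty}\limsup_{n\to\infty}\frac1{V_n(E)}\bigg|\#(\Omega\cap\Z^n)-\sum_{f\in\LL,\ \|f'\|_E\le T}\int_\Omega e^{2\pi i\nu(f)}\,dP\bigg|=0.
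\]
\end{theorem}

We record some elementary bounds. A monic polynomial of degree $d$ has supremum at least $(\capa K)^d$ on a compact set $K$. As $M_d'$ is monic, every $f\in\LL$ of degree $d\ge1$ has $\|f'\|_E\ge R^{d-1}$. For the same reason, if $\|f'\|_E\le T$ and the coefficients of $M_{k+1},M_{k+2},\dots$ in $f$ are given, then the coefficient of $M_k$ lies in an interval of length $2TR^{1-k}$. Hence for $R>1$
\begin{equation}\label{count}
 \#\{f\in\LL:\|f'\|_E\le T\}\le e^{C\log^2T},\qquad T\ge2.
\end{equation}
By the Bernstein--Walsh inequality and Cauchy's estimate, any polynomial $f$ of degree $d\ge1$ satisfies
\begin{equation}\label{bern}
 |f'|+d^{-1}|f''|\le C\|f'\|_E\qquad\text{within distance $1/d$ of $E$.}
\end{equation}

Finally we need a standard energy estimate. Let $W(P)$ be the supremum of $(\nu-n\mu)(a)$ over real $1$-Lipschitz functions $a$.

\begin{lemma}\label{energy}
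Let $\beta=1$ or $2$, with no symmetry assumed if $\beta=2$. The polynomials with $W>s$ and with all roots within distance $1/n$ of $E$ have volume at most $R^{\beta n^2/2}\exp(Cn\log n-cs^2)$, for $n\ge2$.
\end{lemma}

\begin{proof}
Let $\nu'$ be obtained from $\nu$ by spreading each atom over a circle of radius $1/n$. On the support of $\nu'$ we have $\int\log|z-w|\,d\mu(w)\le\log R+C/n$. By subharmonicity,
\[
 \sum_{j\ne k}\log|z_j-z_k|\le n\log n-I(\nu')\le n^2\log R+Cn\log n-I(\nu'-n\mu).
\]
In the definition of $W$ we may subtract a constant from $a$ and cut it off outside a fixed disc. The Cauchy--Schwarz inequality for the Dirichlet integral then gives $W\le1+CI(\nu'-n\mu)^{1/2}$. Now integrate \eqref{dens}.
\end{proof}

\section{Proofs of Theorem~\ref{main} and Corollary~\ref{cor}}\label{s3}

We first show that for each real polynomial $f$ and any sets $S_n\subset\KK_n$,
\begin{equation}\label{char}
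 \int_{P\in\Omega_n(E),\ \kk(P)\in S_n}e^{2\pi i\nu(f)}\,dP=A_n\Big(\sum_{\kk\in S_n}p(\kk)\gamma_n(f,\kk)+o(1)\Big).
\end{equation}
The case $f=0$, $S_n=\KK_n$ is Theorem~\ref{main}(i).

\subsection{Model domains}
Parametrize $\partial E_i$ by the unit circle so that normalized arc length corresponds to $\mu/\omega_i$. This parametrization is analytic. Use it to glue $\{|u|\ge1\}\cup\{\infty\}$ to $E_i$, and uniformize the resulting sphere. We obtain an analytic domain $\Sigma_i$ of capacity one and a conformal map $g_i:\Sigma_i\to E_i$, which carries $\mu_i\equiv\mu_{\Sigma_i}$ to the restriction of $\mu/\omega_i$. The choices can be made so that $g_{\bar i}(\bar w)=\overline{g_i(w)}$ for all $i$.

We regard the $\Sigma_i$ as lying in separate planes and write $g$ for the union of the $g_i$. For $w\in\Sigma_i$, $w'\in\Sigma_j$ put
\[
 L(w,w')\equiv\begin{cases}\log|g_i[w,w']|,&i=j,\\ \log|g_i(w)-g_j(w')|,&i\ne j,\end{cases}
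 \qquad \tilde a(w)\equiv\frac12\log\frac{|g_i'(w)|}{\omega_i}.
\]
These are real parts of functions holomorphic near $\Sigma_i\times\Sigma_j$ and $\Sigma_i$. We also write $L$ for the associated bilinear form on measures. Let $b_i$ be the function $b$ for $\Sigma_i$. Equilibrium potentials are constant on the sets, and $2\pi\,d\mu_i/ds=e^{-b_i}$. Therefore
\begin{equation}\label{const}
 \sum_j\omega_j\int L(w,w')\,d\mu_j(w')=\log R\ \text{ on }\Sigma_i,\qquad
 \tilde a+\tfrac12b_i=a_*\circ g\ \text{ on }\partial\Sigma_i.
\end{equation}

Fix $\kk$, and hence the $n_i$. On each $\Sigma_i$ with $i=\bar i$ take the $\beta=1$ ensemble of degree $n_i$. For each pair $i\ne\bar i$ take the $\beta=2$ ensemble of degree $n_i$ on $\Sigma_i$, and its reflection on $\Sigma_{\bar i}$. Let these ensembles be independent, with fluctuations $Y_i$, and set
\[
 X\equiv\sum_i(k_i\mu_i+Y_i).
\]
Let $Z$ be the product of their volumes, with a factor $2^{n_i}$ for each pair. Substitute $z=g(w)$ in \eqref{dens}. The density relative to the model ensembles is
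\[
 Z\exp\Big(\frac12\sum_{j,k}L(w_j,w_k)+\frac12\sum_j\log|g'(w_j)|\Big).
\]
Since $X$ has total mass zero, \eqref{const} gives
\begin{equation}\label{reweight}
\begin{aligned}
 \int_{\kk(P)=\kk}e^{2\pi i\nu(f)}dP={}&R^{n^2/2}e^{n\mu(a_*)+2\pi in\mu(f)}\,Z\prod_i\omega_i^{n_i/2}\\
 &\times\E\exp\Big(\tfrac12L(X,X)+X(\tilde a+2\pi i\re f\circ g)\Big).
\end{aligned}
\end{equation}

By Lemma~\ref{energy}, the set $\{W>n^{3/5}\}$ has volume $o(A_n)$, and we remove it from both sides. On the rest, $|\kk|$ and the $\|Y_i\|$ are $O(n^{3/5})$. In this range Theorems~\ref{limit} and \ref{nonzero}, \eqref{disc} and Stirling's formula give
\begin{equation}\label{stirling}
 Z\prod_i\omega_i^{n_i/2}=(c+o(1))\Big(\frac{2\pi e}n\Big)^{n/2}n^{-\ell/4}\prod_i\Big(\frac{n\omega_i}{n_i}\Big)^{n_i/2}.
\end{equation}
The last product is at most $1$, and it tends to $1$ for bounded $\kk$.

\subsection{Uniform integrability}
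Expand $L$ in Faber polynomials. If $\varrho>1$ is close enough to $1$, then $L(X,X)$ is a real quadratic form in the $k_i$ and the $Y_i(F_j)$, whose coefficients with indices $j,j'$ are $O(\varrho^{-2(j+j')})$. Let $L_d$ be the part with $j,j'\le d$. Then
\[
 |L(X,X)-L_d(X,X)|\le\eps_d\Big(|\kk|^2+\sum\|Y_i\|^2\Big),\qquad\eps_d\to0\text{ as }d\to\infty.
\]

Suppose for a moment that the $Y_i$ are smooth densities of mass zero on $\partial\Sigma_i$. On densities of total mass zero on a finite union of disjoint smooth curves, $I$ is equivalent to the square of the $H^{-1/2}$ norm. Hence
\begin{equation}\label{coerc}
 L(X,X)=\sum I(Y_i)-I(g_*X)\le(1-c)\sum I(Y_i)-c|\kk|^2.
\end{equation}
By \eqref{normI}, the same bound holds for $L_d$ for all large $d$, with $c/2$ in place of $c$. The least value of $I(Y)$ with $Y(F_1),\dots,Y(F_d)$ prescribed is
\[
 I_d(Y)\equiv\max\{Y(\re f)^2:\ \deg f\le d,\ D(\re f)=1\}.
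\]
For a symmetric $Y$ on a symmetric domain, real $f$ suffice. Now $L_d$ depends only on $\kk$ and the prescribed values. So for the random $Y_i$ as well,
\[
 L(X,X)\le(1-c)\sum I_d(Y_i)+\eps_d\sum\|Y_i\|^2-c|\kk|^2,
\]
with a new $c>0$ independent of $d$.

Each model ensemble occurs $\beta$ times in these sums. Apply Theorem~\ref{fluct}(ii) to a finite net of polynomials $f$. It follows that for every $\theta<1$, the expectation of $\exp(\theta\beta I_d(Y_i)/2)$ over $\{\|Y_i\|\le Cn^{3/5}\}$ is bounded. Also $|X(\tilde a)|\le C(|\kk|+\sum\|Y_i\|)$. Choose $q>1$ with $q^2(1-c)<1$, and then take $d$ large. H\"older's inequality, independence and Theorem~\ref{fluct}(i) give
\begin{equation}\label{UI}
 \E\Big[\exp q\big(\tfrac12L(X,X)+X(\tilde a)\big);\ W\le n^{3/5}\Big]\le Ce^{-c|\kk|^2}.
\end{equation}

\subsection{The Gaussian integral}
By Theorem~\ref{fluct}(iii), and by (i) with a smaller $\varrho$, the vector $(Y_i)$ converges in law for the norm $\|\cdot\|$. The limit is Gaussian. Its Cameron--Martin form is $\sum I(Y_i)$, restricted to symmetric vectors, and its mean is the maximizer of $\sum(Y_i(b_i)-I(Y_i))$. By \eqref{UI} we may pass to this limit in \eqref{reweight}, uniformly for bounded $\kk$, and the large $\kk$ contribute little.

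For a centered Gaussian vector with Cameron--Martin form $I$, a trace class quadratic form $Q\le(1-c)I$ and a continuous linear form $\lambda$, one has
\[
 \E\,e^{Q/2+\lambda}=\det(1-Q)^{-1/2}\exp\max\big(Q/2+\lambda-I/2\big).
\]
We apply this after subtracting the mean, and use \eqref{const} and \eqref{coerc}. For a real symmetric function $a$ harmonic near $E$, the limiting value of $\E\exp(\frac12L(X,X)+X(\tilde a+a\circ g))$ is then a positive constant, independent of $\kk$ and $a$, times
\[
 \exp\max\big\{X'(a_*+a)-\tfrac12I(X'):\ X'(\partial E_i)=k_i\text{ for all }i\big\}.
\]
The maximizer is unique and hence symmetric, so the symmetry constraint has been dropped. The potential of $X_\kk$ is locally constant on $\partial E$. So $X_\kk$ is $I$-orthogonal to the densities in \eqref{sigma}, and the last expression equals
\[
 p(\kk)\exp\big(X_\kk(a)+\tfrac12\sigma(a_*+a,a_*+a)\big).
\]
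Take $a=t\re f$ and continue analytically to $t=2\pi i$. Together with \eqref{reweight} and \eqref{stirling} this proves \eqref{char}, where $C(E)$ is the product of the positive constants that have appeared.

\subsection{Integer points}
Let $R>1$. By \eqref{sigma} and \eqref{bern}, a polynomial $f$ of degree $d$ satisfies
\begin{equation}\label{lower}
 \sigma(\re f,\re f)\ge\frac1{2\pi}\int_E|f'|^2dA\ge c\,d^{-2}\|f'\|_E^2.
\end{equation}
For $f\in\LL$ we have $d\le1+C\log\|f'\|_E$. By \eqref{count}, the series $\Theta_n(\kk)$ therefore converges absolutely and uniformly in $n,\kk$.

Let $(y_j)$ be the Gaussian sequence with $\E\exp(2\pi i\sum t_jy_j)=\gamma_n(\sum t_jM_j,\kk)$. By \eqref{lower}, the conditional variance $v_j$ of $y_j$ given $y_1,\dots,y_{j-1}$ is at least $cR^{2j}/j^2$. It does not depend on $n$ or $\kk$. By Poisson summation, the part of $\Theta_n(\kk)$ with $\deg f\le d$ is the sum over $\Z^d$ of the density of $(y_1,\dots,y_d)$. Sum successively over $y_d,\dots,y_1$. The sum over $y_j$ is a value of a periodized Gaussian density of variance $v_j$. Such a density has a positive minimum, and it is $1+O(e^{-2\pi^2v_j})$. Hence $c\le\Theta_n(\kk)\le C$.

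Part (i) verifies the hypothesis of Theorem~\ref{poisson}. That theorem and \eqref{char} give
\begin{equation}\label{sector}
 \#\{P\in\Omega_n(E)\cap\Z^n:\kk(P)\in S_n\}=A_n\Big(\sum_{\kk\in S_n}p(\kk)\Theta_n(\kk)+o(1)\Big).
\end{equation}
Taking $S_n=\KK_n$ completes the proof of Theorem~\ref{main}.

\subsection{Proof of Corollary~\ref{cor}}
We have $N_j(E)\le CA_j$ for all $j$. So the number of reducible polynomials counted by $N_n(E)$ is at most
\[
 C\sum_{1\le j\le n/2}A_jA_{n-j}\le CA_n\sum_{j\ge1}\big(enR^{-n}\big)^{j/2}=o(A_n).
\]
Each irreducible polynomial accounts for $n$ algebraic integers. The statement on total variation follows from \eqref{sector}, since the sets $S_n$ are arbitrary.

\section{Lattice points, proof of Theorem~\ref{poisson}}\label{s4}

\subsection{Notation}
Set $\delta\equiv n^{-3}$, $m\equiv\lceil\log^4n\rceil$, $\eta\equiv e^{-m^2}$ and $V_n\equiv V_n(E)$. Choose conformal maps $\varphi_i:\D\to E_i$ with $\varphi_{\bar i}(\bar w)=\overline{\varphi_i(w)}$. Let $E^\pm\equiv\bigcup_i\varphi_i((1\pm\delta)\D)$, and define $\Omega^\pm$ like $\Omega$, with $E^\pm$ in place of $E$ and the same allowed numbers $n_i$. The map $\varphi_i(w)\mapsto\varphi_i((1\pm\delta)w)$ carries $\Omega$ onto $\Omega^\pm$, with Jacobian $1+O(n^2\delta)$ by \eqref{jac}. Thus for fixed $f\in\LL$
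\begin{equation}\label{pm}
 \int_{\Omega^\pm}e^{2\pi i\nu(f)}dP=\int_\Omega e^{2\pi i\nu(f)}dP+o(V_n).
\end{equation}

Put $y_k\equiv\nu(M_k)$. The cyclotomic identity $1-zT=\prod_k(1-T^k)^{M_k(z)}$ gives
\begin{equation}\label{cyc}
 1+a_1T+\cdots+a_nT^n=\prod_{k\ge1}(1-T^k)^{y_k}.
\end{equation}
So $a_k+y_k$ is an integer valued polynomial in $y_1,\dots,y_{k-1}$. In particular $a_1,\dots,a_m$ are integers if and only if $y_1,\dots,y_m$ are.

Let $K$ be the $1$-periodization of $\eta^{-1}(1-|y|/\eta)_+$. We compare the counting measure $\lambda_0$ on $\Z^n$ with
\[
 d\lambda_1\equiv K(y_1)\cdots K(y_m)\,dP.
\]

\subsection{Comparison of the two measures}

\begin{lemma}\label{compare}
We have
\[
 \lambda_0(\Omega)\le(1+o(1))\lambda_1(\Omega^+)+o(V_n),\qquad
 \lambda_1(\Omega^-)\le(1+o(1))\lambda_0(\Omega)+o(V_n).
\]
\end{lemma}

\begin{proof}
Write either inequality as $\lambda(\Omega')\le(1+o(1))\lambda'(\Omega'')+o(V_n)$. Let $\Gamma=\partial E^+$ in the first case and $\Gamma=\partial E$ in the second. The roots of any $P\in\Omega'$ lie inside $\Gamma$, at distance at least $c\delta$ from it. For $P$ without zeros on $\Gamma$, define
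\[
 \|Q\|_P\equiv\max_\Gamma|Q/P|.
\]
By Rouch\'e's theorem, if $P\in\Omega'$ and $P'$ is real and monic of degree $n$ with $\|P'-P\|_P<1$, then $P'\in\Omega''$. Call $P\in\Omega'$ \emph{good} if $\min_\Gamma|P|\ge R^{n/2}$.

\emph{Step 1: the remaining polynomials have measure $o(V_n)$.} Divide them into $n^{O(n)}$ classes by recording the squares, in a grid of mesh $n^{-5}$, that contain the roots. As in \cite{LT}, we estimate one coefficient at a time. Fix a class and a member $P_0$. All members satisfy $|P|\le2|P_0|$ on $\Gamma$. If two members share $a_1,\dots,a_{k-1}$, their difference $Q=\alpha z^{n-k}+\cdots$ satisfies $|Q/P_0|\le4$ on $\Gamma$. The maximum principle outside $\Gamma$ gives
\[
 |\alpha|\le4(\capa\Gamma)^k\le CR^k.
\]
Since $P_0$ is not good, we also have $|Q|\le8R^{n/2}$ on an arc of diameter $n^{-5}$. This arc has capacity at least $n^{-5}/4$, so
\[
 |\alpha|\le8R^{n/2}(4n^5)^{n-k}\le R^{k-n/4}\qquad\text{if }n-k\le cn/\log n.
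\]
For either measure, given $a_1,\dots,a_{k-1}$, an interval of length $h$ in $a_k$ has mass at most $h+1$. The total measure of all the classes is thus at most
\[
 R^{n^2/2}\exp(Cn\log n-cn^2/\log n)=o(V_n).
\]

\emph{Step 2: a basis adapted to a good polynomial $P_0$.} For $1\le k\le n$ we construct a real monic $q_k$ of degree $n-k$ with
\begin{equation}\label{basis}
 \|q_k\|_{P_0}\le n^{4k}\quad(k\le m),\qquad\|q_k\|_{P_0}\le R^{-k/4}\quad(k>m).
\end{equation}
Choose $k$ of the $n$ roots at random, without replacement, and let $h_k$ be the monic polynomial with these roots. For $z\in\Gamma$, the numbers $\log|z-z_j|$ lie in an interval of length $C\log n$, and their mean is at least $\frac12\log R$. Hoeffding's inequality, which holds for sampling without replacement \cite{H}, gives
\[
 \Prob\big(|h_k(z)|<R^{3k/8}\big)\le\exp(-ck/\log^2n).
\]
For $k>m$, a union bound over an $n^{-5}$-net of $\Gamma$ yields a choice with $|h_k|\ge R^{k/4}$ on $\Gamma$. For $k\le m$, every choice has $|h_k|\ge(c\delta)^k$. Let $q_k$ be obtained from $P_0/h_k$ by taking real parts of the coefficients. As $\Gamma$ is symmetric, \eqref{basis} follows.

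\emph{Step 3: cells.} Write a real monic polynomial of degree $n$ as $P_0+\sum t_kq_k$. Then $(y_1,\dots,y_m,t_{m+1},\dots,t_n)$ are volume preserving coordinates. To each integer polynomial attach the cell on which the $y_k$, $k\le m$, differ from its own by at most $\eta$, and the $t_k$, $k>m$, differ from its own by an element of $[-\frac12,\frac12)$. For fixed integers $y_1,\dots,y_m$, the integer polynomials form a translate of a unitriangular lattice in $(t_k)_{k>m}$. Hence the cells are disjoint, they carry both $\lambda_0$ and $\lambda_1$, and each has mass one for both measures.

Suppose a cell contains a polynomial with all roots inside $\Gamma$, so that $|a_k|\le(Cn)^k$ for this polynomial. By \eqref{cyc}, $a_1,\dots,a_m$ vary by at most $\eta n^{Cm}$ over the cell. The coefficient of $z^{n-k-j}$ in $q_k$ is at most $(Cn)^j$. Solving a triangular system, we see that $t_1,\dots,t_m$ also vary by at most $\eta n^{Cm}$. By \eqref{basis}, the diameter of the cell for $\|\cdot\|_{P_0}$ is at most
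\[
 \eta n^{Cm}+CR^{-m/4}\le n^{-10}.
\]

\emph{Step 4: double counting.} Let $U(P,\rho)$ be the set of real monic $Q$ of degree $n$ with $\|Q-P\|_P\le\rho$. Put $\eps=n^{-2}$, and let $v(P)$ be the volume of $U(P,\eps)$. Below, $\eps_1,\eps_2,\eps_3$ are suitable numbers of the form $\eps+O(\eps^2)$. Each ball $U(P,\eps_j)$ has volume $(1+o(1))v(P)$. If $Q\in U(P,2\eps)$, the norms $\|\cdot\|_P$ and $\|\cdot\|_Q$ agree up to a factor $1+O(\eps)$, and so $v(Q)=(1+o(1))v(P)$.

Let $\mathcal A$ be the set of good polynomials and $\mathcal A'\equiv\bigcup_{P\in\mathcal A}U(P,\eps)$. For $Q\in\mathcal A'$, use the cells of a good $P_0$ with $Q\in U(P_0,\eps)$. Step 3 shows that $\lambda(U(Q,\eps_1))\le\lambda'(U(Q,\eps_2))$. Therefore
\[
\begin{aligned}
 \lambda(\mathcal A)&=\int_{\mathcal A}\int_{U(P,\eps)}\frac{dQ}{v(P)}\,d\lambda(P)
 \le(1+o(1))\int_{\mathcal A'}\frac{\lambda(U(Q,\eps_1))}{v(Q)}\,dQ\\
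 &\le(1+o(1))\int_{\mathcal A'}\frac{\lambda'(U(Q,\eps_2))}{v(Q)}\,dQ
 \le(1+o(1))\int_{\Omega''}\int_{U(P',\eps_3)}\frac{dQ}{v(P')}\,d\lambda'(P').
\end{aligned}
\]
The last integral is $(1+o(1))\lambda'(\Omega'')$.
\end{proof}

\subsection{Oscillatory integrals}\label{osc}

\begin{lemma}\label{decay}
Uniformly for $f\in\LL$ of degree $d$ with $1\le d\le m$,
\[
 \bigg|\int_{\Omega^\pm}e^{2\pi i\nu(f)}dP\bigg|\le CV_n\Big(\exp\big(-\|f'\|_E^{1/4}\big)+e^{-n}\Big).
\]
\end{lemma}

\begin{proof}
For $z=\varphi_j(w)\in E^+$ put
\[
 \chi(z)\equiv H^{-1}\re\big(iw(f\circ\varphi_j)'(w)\big),\qquad T_t(z)\equiv\varphi_j\big(e^{it\chi(z)}w\big),
\]
where $H=Cd\|f'\|_E\ge1$. By \eqref{bern} we can choose $C$ so that $|\chi|\le1$ and $\chi$ is $1$-Lipschitz. The function inside the real part is holomorphic and vanishes at $w=0$. On the unit circle, the mean square of its real part is therefore half that of its modulus. Using \eqref{bern} again,
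\begin{equation}\label{chi}
 \mu(\chi^2)\ge cH^{-2}\int_{\partial E}|f'|^2ds\ge c\,d^{-3}.
\end{equation}

Note that $\chi(\bar z)=-\chi(z)$. For real $t$ with $|t|\le t_0(E)$, the map $T_t$ is a diffeomorphism of each component of $E^\pm$. It commutes with conjugation and fixes the real points. So it acts on $\Omega^\pm$, and by \eqref{dens} its Jacobian there is
\[
 J_t=\prod_{j<k}T_t[z_j,z_k]\prod_{\im z_j>0}\frac{\partial(T_t(z),T_t(\bar z))}{\partial(z,\bar z)}\bigg|_{z=z_j}.
\]
Each of these $O(n^2)$ factors is holomorphic in $t$ and equals $1+O(|t|)$. Also $J_t>0$ for real $t$. The linear term of $\log J_t$ is thus real, and $|J_{it}|\le e^{Cn^2t^2}$ for small real $t$.

The function $S(t)\equiv\sum_jf(T_tz_j)$ is holomorphic, and it is real for real $t$. It satisfies $S'(0)=H\nu(\chi^2)$, and $|S''(t)|\le CnH$ for $|t|\le1/n$ by \eqref{bern}. The identity
\[
 \int_{\Omega^\pm}e^{2\pi iS(0)}dP=\int_{\Omega^\pm}e^{2\pi iS(t)}J_t\,dP
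\]
holds for small real $t$, and hence for small complex $t$. Take $t=i/(n\sqrt H)$. The integrand on the right is then at most $C\exp(-2\pi\sqrt H\,\nu(\chi^2)/n)$ in modulus. By \eqref{chi} and Lemma~\ref{energy} with $s=n^{3/5}$, we have $\nu(\chi^2)/n\ge cd^{-3}$ outside a set of volume $e^{-n}V_n$. Since $d\le1+C\log\|f'\|_E$, the lemma follows.
\end{proof}

We can now prove Theorem~\ref{poisson}. Expanding $K$ in a Fourier series gives
\[
 \lambda_1(\Omega^\pm)=\sum_{f=\sum_{k\le m}j_kM_k\in\LL}\ \prod_{k\le m}\Big(\frac{\sin\pi\eta j_k}{\pi\eta j_k}\Big)^2\int_{\Omega^\pm}e^{2\pi i\nu(f)}dP.
\]
The weights lie in $[0,1]$ and tend to $1$ for fixed $f$. Their sum is $K(0)^m=e^{m^3}$, so the term $e^{-n}$ in Lemma~\ref{decay} contributes $o(V_n)$ in total. The other term is summable over $\LL$ by \eqref{count}. The theorem now follows from \eqref{pm} and Lemma~\ref{compare}.

\section{Asymptotics of the Pfaffian, proofs of Theorems~\ref{limit} and \ref{fluct}}\label{s5}

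\subsection{Proof of Theorem~\ref{limit}}\label{pfaff}
We rescale all domains to capacity one. The curves $\partial(g_n\Sigma)$ have Schwarz reflections defined on a common neighborhood. So their exterior maps extend univalently to a common region $|u|>r_0$, $r_0<1$, and converge there to $\psi$. Thus their coefficients $b_{jl}$ converge, and \eqref{faber} holds with uniform constants.

Take $q_j=F_j'/j$. For $\beta=2$ the volume is the Gram determinant of $q_1,\dots,q_n$ in $L^2(\Sigma,dA)$. Stokes' theorem and \eqref{faber} give
\[
 \int_\Sigma F_j'\overline{F_k'}\,dA=\pi\sqrt{jk}\,(1-BB^*)_{jk}.
\]
So $Z_{n,2}(\Sigma)$ is $\pi^n/n!$ times the determinant of the $n\times n$ section of $1-BB^*$. The claim follows, as in \cite{JV}.

Now let $\beta=1$. For functions analytic on the unit circle define
\begin{equation}\label{circle}
\begin{aligned}
 [F,G]\equiv{}&F(1)G(-1)-F(-1)G(1)\\
 &-\int_1^{-1}\big(F(1/u)\,dG(u)-G(1/u)\,dF(u)\big),
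\end{aligned}
\end{equation}
where the integral is along the upper semicircle. For polynomials $F,G$ we claim that
\[
 \langle F',G'\rangle=[F\circ\psi,G\circ\psi].
\]
Indeed, let $x_\pm=\psi(\pm1)$ be the endpoints of $\Sigma\cap\R$. The first term of \eqref{skew} equals
\[
 \int_{x_-}^{x_+}(FG'-GF')\,dx+F(x_+)G(x_-)-F(x_-)G(x_+).
\]
By Stokes' theorem, the second is $-\oint(F(\bar z)\,dG(z)-G(\bar z)\,dF(z))$ around the upper half of $\Sigma$. The integrals along $\R$ cancel, which proves the claim.

Let $\PP_n(H_1,\dots,H_n)$ be the Pfaffian of $([H_j,H_k])$, bordered by the numbers $H_j(1)-H_j(-1)$ if $n$ is odd. This is an alternating multilinear form, independent of $\Sigma$. By \eqref{pf},
\begin{equation}\label{VP}
 V_n(\Sigma)=\frac1{n!}\PP_n(G_1,\dots,G_n).
\end{equation}

From \eqref{circle}, $[u^j,u^k]=0$ if $j-k$ is even, and $[u^j,u^k]=4k/(k-j)$ if $j$ is odd and $k$ is even. This holds for all integers $j,k$. Write $\varepsilon(x)\equiv(-1)^x$. Cauchy's determinant gives
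\begin{equation}\label{prod}
 \PP_n(u^{x_1},\dots,u^{x_n})=2^n\prod_{x_j\text{ even}}x_j\prod_{j<k}(x_k-x_j)^{\varepsilon(x_j)\varepsilon(x_k)}
\end{equation}
if exactly $\lceil n/2\rceil$ of the $x_j$ are odd. Otherwise the left side is zero. The case of odd $n$ follows from that of $n+1$ by letting an even $x_{n+1}$ tend to infinity.

Call a sequence of integers $x=(x_1,x_2,\dots)$ \emph{finite} if $J(x)\equiv\{j:x_j\ne j\}$ is finite. Set
\[
 \alpha_n(x)\equiv\frac{\PP_n(u^{x_1},\dots,u^{x_n})}{\PP_n(u,\dots,u^n)}.
\]
Suppose $\alpha_n(x)\ne0$. The set $\{x_1,\dots,x_n\}$ arises from $\{1,\dots,n\}$ by removing a set $H$ and adding a set $H'$ of the same size, disjoint from $\{0,\dots,n\}$. Give $y\in H'$ the charge $c(y)=\varepsilon(y)$, and give $y\in H$ the charge $c(y)=-\varepsilon(y)$. The parity condition says that the total charge is zero. By \eqref{prod},
\begin{equation}\label{ratio}
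 |\alpha_n(x)|=\frac{\prod_{y\in H'}m_n(y)}{\prod_{y\in H}m_n(y)}\prod_{\substack{y<y'\\ y,y'\in H\cup H'}}|y-y'|^{c(y)c(y')}.
\end{equation}
Here, with $w(k)\equiv\prod_{i=1}^ki^{\varepsilon(i)}$,
\[
 m_n(y)\equiv|y|^{(1+\varepsilon(y))/2}\cdot\begin{cases}w(n-y)/w(-y),&y<0,\\ w(y-1)\,w(n-y),&1\le y\le n,\\ w(y-1)/w(y-n-1),&y>n.\end{cases}
\]
Wallis' formula reads
\begin{equation}\label{wallis}
 w(k)=\big(\sqrt{\pi/2}+o(1)\big)(k+1)^{\varepsilon(k)/2}.
\end{equation}

\begin{lemma}\label{corner}
For every finite $x$ the limit $\alpha(x)\equiv\lim_n\alpha_n(x)$ exists. If $j\le n$ and $x_j\le n$ for all $j\in J(x)$, then
\begin{equation}\label{bound}
 |\alpha_n(x)|\le\prod_{j\in J(x)}\big(2j(1+|x_j|)\big)^C,
\end{equation}
with an absolute constant $C$.
\end{lemma}

\begin{proof}
Assume the stated conditions on $n$. Whether $\alpha_n(x)$ vanishes, and its sign, are then independent of $n$. Suppose it does not vanish. Then $H\subset J(x)$, and $H'$ consists of negative numbers $x_j$ with $j\in J(x)$.

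In \eqref{ratio} only the factors $w(n-y)$ depend on $n$. Divide each of them by $\sqrt{\pi/2}\,n^{\varepsilon(n)\varepsilon(y)/2}$. This does not change \eqref{ratio}, since $|H|=|H'|$ and the total charge is zero. By \eqref{wallis} each quotient tends to $1$, so the limit exists.

For all $y\le n$, each quotient and its reciprocal are at most $C(1+|y|)$. The last product in \eqref{ratio} is the modulus of a Cauchy determinant of size $|H|$, with entries of modulus at most one. So it is at most $|H|!\le\prod_{j\in J(x)}j$. This gives \eqref{bound}.
\end{proof}

Expand \eqref{VP} using \eqref{faber}. Let $\mathcal X$ be the set of finite $x$ with $x_j<0$ for all $j\in J(x)$, and put $b(x)\equiv\prod_{j\in J(x)}b_{j,-x_j}$. Then
\begin{equation}\label{series}
 \frac{V_n(\Sigma)}{d_n}=\sum_{x\in\mathcal X,\ J(x)\subset[1,n]}b(x)\alpha_n(x)\ \longrightarrow\ \sum_{x\in\mathcal X}b(x)\alpha(x)\equiv\tau_1(\Sigma).
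\end{equation}
The convergence is dominated, because for every $C$
\begin{equation}\label{dom}
 \prod_{j\ge1}\Big(1+C\sum_{l\ge1}r^{j+l}\big(2j(1+l)\big)^C\Big)<\infty.
\end{equation}
The same domination applies to the varying domains $g_n\Sigma$. This proves Theorem~\ref{limit}.

\subsection{Proof of Theorem~\ref{fluct}}\label{clt}
Here we use Theorem~\ref{nonzero}, whose proof in Section~\ref{s6} depends only on Subsection~\ref{pfaff}. Write $\mu=\mu_\Sigma$ and $\Phi=\psi^{-1}$. We may assume $f=\sum_{k\ge1}f_kF_k$. Let $v$ be the polynomial part at infinity of $(\Phi/\Phi')\sum f_k\Phi^k$. Outside $\Sigma$ we have $\int(z-w)^{-1}d\mu(w)=\Phi'(z)/\Phi(z)$, so taking polynomial parts gives
\begin{equation}\label{vf}
 \int v[z,w]\,d\mu(w)=f(z).
\end{equation}

We also need $\mu(v')$. Write $\log\psi'(u)=\sum_{k\ge1}\lambda_ku^{-k}$, and write $v\circ\psi=u\psi'A$, where $A(u)=\sum f_ku^k+O(u^{-2})$ at infinity. Then $v'\circ\psi=(uA)'+Au\psi''/\psi'$, whose constant term is $-\sum k\lambda_kf_k$. On the other hand, let $Y_b$ be the maximizer in \eqref{sigma} for $a=b$. Its potential $-\int\log|z-w|\,dY_b(w)$ equals $\re\sum\lambda_k\Phi(z)^{-k}$ outside $\Sigma$. By \eqref{gen}, $Y_b(F_k)=k\lambda_k$. Hence
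\begin{equation}\label{mean}
 -\re\mu(v')=Y_b(\re f)=D(\re f,b).
\end{equation}

Let $M$ be the supremum of $|v|$ on $\Sigma(\varrho^{1.1})$. We allow $f$ to depend on $n$, subject to $M\le n^{3/4}$. Put
\[
 g(z)=z+\frac{v(z)}n,\qquad L(z,w)=\log|g[z,w]|,\qquad H(z)=\int L(z,w)\,d\mu(w).
\]
On $\Sigma(\varrho^{1.05})$ these are real parts of holomorphic functions, and by \eqref{vf} those functions satisfy the estimates
\[
 L=O(M/n),\qquad H=n^{-1}\re f+O(M^2/n^2).
\]
In particular $|L(Y,Y)|\le C(M/n)\|Y\|^2$ and $L(\mu,\mu)=O(M^2/n^2)$. The variational definition of capacity and \eqref{normI} give
\[
 \log\capa g\Sigma=\max_{Y'}\big(L(\mu+Y',\mu+Y')-I(Y')\big)=L(\mu,\mu)+\big(1+O(M/n)\big)D(H),
\]
where $Y'$ runs over densities of mass zero on $\partial\Sigma$.

By \eqref{jac} and Theorems~\ref{limit} and \ref{nonzero},
\[
 \E\exp\frac\beta2\big(L(\nu,\nu)+\nu(\log|g'|)\big)=(1+o(1))(\capa g\Sigma)^{\beta n(n+1)/2}.
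\]
Insert $\nu=n\mu+Y$ and cancel the term $n^2L(\mu,\mu)$. With \eqref{mean} we obtain, uniformly for $M\le n^{3/4}$,
\begin{equation}\label{laplace}
\begin{gathered}
 \E\,e^{\beta(Y(\re f)+\mathcal E)}=(1+o(1))\exp\frac\beta2\big(D(\re f)+D(\re f,b)\big),\\
 |\mathcal E|\le\frac{CM}n\big(1+M+\|Y\|\big)^2.
\end{gathered}
\end{equation}

(i) We may assume that $n$ and $s$ are large. For $s\ge n^{3/5}$ the claim follows from Lemma~\ref{energy}, since $\|Y\|\le CW$ and $Z_{n,\beta}(\Sigma)\ge n^{-Cn}$. Let $s\le n^{3/5}$ and suppose $s<\|Y\|\le2s$. Then $Y(\re\zeta F_k)\ge s\varrho^k/2$ for some $k$ with $\varrho^k\le Cn$ and some $\zeta\in\{\pm1,\pm i\}$, real if $\beta=1$.

Apply \eqref{laplace} to $f=\kappa sk\varrho^{-k}\zeta F_k$, where $\kappa>0$ is a small constant. Cauchy's formula gives $M\le Csk\varrho^{k/10}\le sn^{0.11}$. On the event in question, $\mathcal E=o(s^2)$ and $Y(\re f)\ge\kappa ks^2/2$. The right side of \eqref{laplace} is at most $2\exp(C\kappa^2s^2+Cs)$. So this event has probability at most $2e^{-cks^2}$. Sum over $k$, $\zeta$ and dyadic values of $s$.

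(ii) Apply \eqref{laplace} to $sf$. For a fixed $C_1$, we have $\mathcal E=o(1+s^2)$ on $\{\|Y\|\le C_1s\}$. Hence
\[
 \Prob\big(Y(\re f)>s,\ \|Y\|\le C_1s\big)\le C\exp\big(-\beta s^2/2+Cs+o(s^2)\big).
\]
For large $C_1$, part (i) takes care of the event $\|Y\|>C_1s$.

(iii) Apply \eqref{laplace} to $tf$, with $t\in\R$ fixed. By (i), $Y(\re f)$ is tight, $\mathcal E\to0$ in probability, and the exponentials are uniformly integrable. Every subsequential limit therefore has the Laplace transform of the stated Gaussian.

\section{Differential equations for $B$ and $\tau_1$, and proof of Theorem~\ref{nonzero}}\label{s6}

\subsection{Plan of the proof}
The terms of the series \eqref{series} can have either sign, so it is not evident that the sum is nonzero. We deform $\Sigma$ to a disc. Along the deformation the Faber polynomials satisfy a Riccati equation, driven by a vector field on the circle that preserves the form \eqref{circle}. This yields a scalar linear equation for $\tau_1$, which we then integrate.

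The identity in Lemma~\ref{vir} is a constraint of Virasoro type, cf.\ \cite{AvM}. Variational formulae for the Grunsky determinant, such as \eqref{ddet}, are known from \cite{TT}. We give direct proofs of both.

\subsection{An identity for the limits $\alpha(x)$}
Let $\mathbf e_j$ be the $j$th unit sequence, and let $\iota=(1,2,3,\dots)$.

\begin{lemma}\label{vir}
For every finite $x$ and every $k\ge1$,
\begin{equation}\label{vireq}
 \sum_{j\ge1}x_j\big(\alpha(x+k\mathbf e_j)-\alpha(x-k\mathbf e_j)\big)=c_k\,\alpha(x),
\end{equation}
where $c_k=-k/4$ for even $k$, and $c_k=0$ for odd $k$.
\end{lemma}

\begin{proof}
The sum is finite, since for large $j$ the sequences $x\pm k\mathbf e_j$ have a repeated entry. The flow of the vector field
\[
 (u^{1+k}-u^{1-k})\,\partial_u=2\sin(k\theta)\,\partial_\theta,\qquad u=e^{i\theta},
\]
fixes $\pm1$ and commutes with $u\mapsto1/u$. So it preserves \eqref{circle} and $\PP_n$. Differentiating along the flow gives
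\[
 \sum_{j\le n}x_j\big(\alpha_n(x+k\mathbf e_j)-\alpha_n(x-k\mathbf e_j)\big)=0.
\]
Apart from bounded $j$, the only terms without a repeated entry are those in
\[
 T_n(x)\equiv\sum_{n-k<j\le n}j\,\alpha_n(x+k\mathbf e_j).
\]
The left side of \eqref{vireq} is therefore $-\lim T_n(x)$.

We apply \eqref{ratio} to a term of $T_n(x)$. The charged points are $j$, $j+k$, and a fixed finite set determined by $x$. By \eqref{wallis}, both $m_n(j)$ and $m_n(j+k)$ are of order $\sqrt n$.

If $k$ is odd, $j$ and $j+k$ have the same charge $\pm1$. In a nonzero term the fixed points then have total charge $\mp2$. Their factors $m_n$ contribute $O(n)$, and their interaction with $j$ and $j+k$ contributes $O(n^{-4})$. Thus $T_n(x)=O(n^{-2})$, as required.

If $k$ is even, $j$ and $j+k$ have opposite charges, and the term vanishes when $\alpha_n(x)=0$. Otherwise the fixed points $y$ have total charge zero, and
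\[
 \frac{\alpha_n(x+k\mathbf e_j)}{\alpha_n(x)\,\alpha_n(\iota+k\mathbf e_j)}=\prod_y\Big(1+\frac k{j-y}\Big)^{c(y)\varepsilon(j)}=1+O(n^{-2}).
\]
Since $\alpha_n(\iota+k\mathbf e_j)=O(1)$, we get $T_n(x)=\alpha_n(x)T_n(\iota)+o(1)$. So \eqref{vireq} holds with some constant $c_k$, and the case $x=\iota$ shows that
\[
 c_k=-\sum_{1\le j<k}j\,\alpha(\iota-k\mathbf e_j).
\]

Put $l=k-j$. By \eqref{prod} and \eqref{ratio}, $j\,\alpha(\iota-k\mathbf e_j)$ equals $1/(k\,w(j)w(l))$ for odd $j$, and $1/(k\,w(j-1)w(l-1))$ for even $j$. Now
\[
 \sum_{a\ge0}\frac{y^a}{w(2a+1)}=(1-y)^{-3/2}.
\]
With $k=2p$, the two sums are therefore $k^{-1}$ times the coefficients of $y^{p-1}$ and $y^{p-2}$ in $(1-y)^{-3}$. Hence
\[
 c_k=-\frac1k\bigg[\binom{p+1}2+\binom p2\bigg]=-\frac k4.\qedhere
\]
\end{proof}

\subsection{The Riccati equation}
Assume that $\capa\Sigma=1$ and, after a real translation, that $\varphi(0)=0$. For $0\le s\le1$, let $\Sigma_s$ be the domain with exterior map $\psi_s(u)=s\psi(u/s)$. Then $\Sigma_0=\D$, $\Sigma_1=\Sigma$, and $b_{jl}(s)=s^{j+l}b_{jl}$. Let $\varphi_s:\D\to\Sigma_s$ be conformal, with $\varphi_s(0)=0$ and $\varphi_s'(0)>0$. The boundaries form an analytic family of analytic curves, so $\varphi_s$ depends analytically on $s$ in a neighborhood of $\D$. We drop the index $s$ and denote $d/ds$ by a dot.

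The circle diffeomorphism $h\equiv\psi^{-1}\circ\varphi$ fixes $\pm1$ and commutes with $u\mapsto1/u$. Hence
\begin{equation}\label{tfield}
 t(u)\equiv-\dot h(h^{-1}(u))=\sum_{k\in\Z}t_ku^{k+1},\qquad t_{-k}=-t_k\in\R,
\end{equation}
and the $t_k$ decay exponentially. Differentiating $\varphi=\psi\circ h$ gives $\dot\psi=t\psi'+\dot\varphi\circ\varphi^{-1}\circ\psi$. Therefore
\[
 \dot G_j=tG_j'+\big(\dot F_j+(\dot\varphi\circ\varphi^{-1})F_j'\big)\circ\psi.
\]
The function in the outer parentheses is holomorphic near $\Sigma$, so it has a Faber expansion. Its coefficients are determined by the fact that $\dot G_j$ contains only negative powers of $u$. Let $\xi_{ji}$ be the coefficient of $u^i$ in $tG_j'$. We obtain
\begin{equation}\label{ric}
 \dot G_j=tG_j'-\sum_{i\ge0}\xi_{ji}G_i,\qquad \xi_{ji}=jt_{i-j}-\sum_{l\ge1}l\,b_{jl}\,t_{i+l}.
\end{equation}

Define $\mathsf A_{jl}\equiv\sqrt{jl}\,t_{l-j}$ and $\mathsf S_{jl}\equiv\sqrt{jl}\,t_{j+l}$ for $j,l\ge1$. The negative powers of $u$ in \eqref{ric} give the matrix Riccati equation
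\[
 \dot B=-\mathsf S+B\mathsf A-\mathsf AB+B\mathsf SB.
\]
The entries of $B$ and of $(1-B^2)^{-1}B$ decay exponentially, so the factors in the following trace may be permuted cyclically. The terms with $\mathsf A$ cancel, and
\begin{equation}\label{ddet}
 \frac d{ds}\log\det(1-B^2)=-2\tr\big((1-B^2)^{-1}B\dot B\big)=2\tr(B\mathsf S).
\end{equation}
From \eqref{tfield} we also have
\begin{equation}\label{dh}
 \frac d{ds}\log\big(h'(1)h'(-1)\big)=-t'(1)-t'(-1)=-4\sum_{k\ge2\text{ even}}kt_k=16\sum_{k\ge1}c_kt_k.
\end{equation}

\subsection{The equation for $\tau_1$}
Write $\tau=\tau_1(\Sigma_s)$. The series \eqref{series} is multilinear in $G_1,G_2,\dots$. Let $\tau^{(j)}(F)$ be the corresponding series with $G_j$ replaced by $F$. By \eqref{bound} and \eqref{dom}, $\tau^{(j)}(u^y)$ grows at most polynomially in $|y|$. So $\tau^{(j)}$ is defined for every $F$ analytic on the circle, and it may be applied termwise to \eqref{ric}. Since $\alpha$ is alternating and vanishes when an entry is zero,
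\[
 \tau^{(j)}(G_i)=\delta_{ij}\tau,\qquad i\ge0.
\]
Differentiate \eqref{series} termwise and use \eqref{ric}. As $\sum_j\xi_{jj}=-\tr(B\mathsf S)$, we get
\[
 \dot\tau=\sum_{j\ge1}\tau^{(j)}(\dot G_j)=\sum_{j\ge1}\tau^{(j)}(tG_j')+\tau\tr(B\mathsf S).
\]
The remaining sum is
\[
 \sum_{j\ge1}\sum_{k\ge1}t_k\sum_{x\in\mathcal X}b(x)\,x_j\big(\alpha(x+k\mathbf e_j)-\alpha(x-k\mathbf e_j)\big).
\]
Nonzero terms have $j\le k+\max(J(x)\cup\{0\})$. So the triple sum converges absolutely, by \eqref{bound}, \eqref{dom} and the decay of $t_k$. Summing first over $j$ and applying Lemma~\ref{vir}, we find that it equals $\tau\sum_{k\ge1}c_kt_k$. With \eqref{ddet} and \eqref{dh} this gives
\[
 \dot\tau=\tau\,\frac d{ds}\Big(\frac12\log\det(1-B^2)+\frac1{16}\log\big(h'(1)h'(-1)\big)\Big).
\]
At $s=0$ we have $\tau=1$, $B=0$ and $h(u)=u$. By uniqueness for this linear equation,
\[
 \tau_1(\Sigma)=\det(1-B^2)^{1/2}\big(h'(1)h'(-1)\big)^{1/16}.
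\]
Since $h'(\pm1)=\varphi'(\pm1)/\psi'(\pm1)$, Theorem~\ref{nonzero} is proved.

\begin{remark}
For the ellipse with $\psi(u)=u+q/u$, $0<q<1$, formula \eqref{tau} gives
\[
 \tau_1=\prod_{k\ge1}(1-q^k)^{1/4}(1+q^k)^{3/4}=1+\frac q2+\frac{q^2}8+\frac{11q^3}{16}+\cdots.
\]
The displayed coefficients can be checked directly from \eqref{series}, with $b_{jl}=q^j\delta_{jl}$.
\end{remark}

\end{document}
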